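# Null-controllability of Baouendi–Grushin heat equations without analyticity or separation of variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove spectral inequalities and null-controllability results for $\partial_tu+\mathcal L^su=\mathbb 1_\omega h$, where $\mathcal L$ is an operator of Baouendi–Grushin type whose coefficients depend on all the variables and are not analytic. On a closed surface, every smooth Hörmander sum of squares of step $k$ is null-controllable from every open set, in every time, when $s>k/2$. This range is optimal. In higher dimension a different law holds: the orders of degeneracy met on the way from $\omega$ can multiply. We give the resulting critical power explicitly. We also show that it is attained by generic smooth perturbations of an analytic operator in dimension three, so that the Laurent–Léautaud tunneling estimate fails there by an arbitrarily large power.

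## 1. Introduction

This paper deals with the null-controllability of
$$\partial_tu+\mathcal L^su=\mathbb 1_\omega h \tag{$E_s$}$$
for degenerate operators modelled on
$$\mathcal L=-\Delta_x-\operatorname{div}_y\bigl(V(x,y)\nabla_y\bigr),\qquad V\ge0 .$$
The question is for which powers $s$ the dissipation overcomes the degeneracy, when $V$ depends on $y$ and is not analytic.

Throughout, $M$ is a closed connected manifold with a smooth positive density and $\omega\subset M$ is open and nonempty. We write $\|\cdot\|_E$ for the norm of $L^2(E)$ and $\|\cdot\|=\|\cdot\|_M$. Operators are identified with their Friedrichs extensions.

### 1.1. Null-controllability, spectral inequalities and analyticity

**Definition 1.1.** Equation $(E_s)$ is *null-controllable from $\omega$ in time $T$* if every initial datum in $L^2(M)$ can be driven to $u(T)=0$ by some $h\in L^2((0,T)\times\omega)$.

By duality, this amounts to the observability inequality
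$$\|e^{-T\mathcal L^s}g\|^2\le C_T\int_0^T\|e^{-t\mathcal L^s}g\|_\omega^2\,dt,\qquad g\in L^2(M). \tag{1.1}$$
Let $\mathcal E(\lambda)$ be the span of the eigenfunctions of $\mathcal L$ with eigenvalue at most $\lambda$. The Lebeau–Robbiano method [LR] reduces (1.1) to an estimate on these spaces.

**Theorem 1.2** ([NTTV, Theorem 2.8]). *Let $\mathcal L\ge0$. If $\|u\|\le Ce^{C\lambda^a}\|u\|_\omega$ for all $\lambda\geq 0$ and $u\in\mathcal E(\lambda)$, then (1.1) holds for all $s>a$ and $T>0$.*

Since the work of Beauchard, Cannarsa and Guglielmi [BCG], Grushin equations have mostly been controlled through a Fourier decomposition in $y$; see [BDE, DKR, HWY]. For $V=|x|^\beta$ with $\beta$ even, Alphonse and Seelmann [AS] identified the critical power $(\beta+2)/4$. Jaming and Wang [JW], whose paper is our starting point, obtained the same sufficient condition for a class of non-analytic potentials $V(x)$, with control sets invariant in $y$. For $s=1$, Boulard, Hayat and Trélat [BHT] recently studied the minimal time on almost-Riemannian surfaces.

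For general sums of squares, the reference result is the following. Vector fields have *step $k$* if their brackets of length at most $k$ span each tangent space.

**Theorem 1.3** (Laurent and Léautaud [LL]). *Let $\mathcal L=\sum X_i^*X_i$ have step $k$. If the manifold, the density and the $X_i$ are real-analytic, then each eigenfunction with eigenvalue $\lambda$ satisfies $\|\varphi\|\le Ce^{C\lambda^{k/2}}\|\varphi\|_\omega$.*

These authors relax analyticity to partial analyticity for some Grushin operators. They stress that removing it is delicate even for qualitative unique continuation, which is due to Bony [Bo] in the analytic case. For smooth coefficients, Watanabe [Wa] proved unique continuation in dimension two. Bahouri [Ba] showed that a smooth zeroth-order term can destroy it in dimension three.

### 1.2. Baouendi–Grushin operators with variable coefficients

In dimension two we need no condition on the set where ellipticity fails.

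**Assumption A1.** $M$ is a surface and $\mathcal L=\sum X_i^*X_i+W$, where the $X_i$ are finitely many smooth real vector fields of step $k\ge2$ and $0\le W\in L^\infty(M)$.

**Theorem 1.4.** *Under Assumption A1, for every $\omega$ and $\varepsilon>0$ there is $C$ such that*
$$\|u\|\le Ce^{C\lambda^{k/2+\varepsilon}}\|u\|_\omega,\qquad u\in\mathcal E(\lambda).$$
*Hence $(E_s)$ is null-controllable from $\omega$ in every time when $s>k/2$.*

The threshold is optimal. Indeed, $-\partial_x^2-\sin^{2k-2}x\,\partial_y^2$ on $\mathbb T^2$ has eigenfunctions of size $e^{-c\lambda^{k/2}}$ away from the degenerate circles, by Agmon's estimate (compare [BCG, LL]).

In arbitrary dimension we consider operators that take the Baouendi–Grushin form near their degenerate set.

**Assumption A2.** $\mathcal L=-\operatorname{div}(\mathbf A\nabla)+W$, with $0\le W\in L^\infty(M)$ and $\mathbf A$ real, symmetric and bounded. Outside a nonempty finite union $Z$ of disjoint closed connected submanifolds $Z_i$, the tensor $\mathbf A$ is locally Lipschitz and positive definite. Each $Z_i$ has a neighbourhood $\{x\in\mathbb R^{n_i}:|x|<r_0\}\times Z_i$, with density $dx\,dy$, in which
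$$\mathcal L=-\Delta_x-\operatorname{div}_y(V(x,y)\nabla_y)+W .$$
For some $0\le\beta_i^-\le\beta_i^+$, the matrix $V$ satisfies:

1. $(\beta_i^--C_0|x|)V\le x\cdot\nabla_xV\le(\beta_i^++C_0|x|)V$;
2. if $n_i=1$, then $V(-x,y)\le C_0V(x,y)$.

Put $k_i^\pm=1+\beta_i^\pm/2$. Call $Z_i$ a *wall* if $n_i=1$, and call the components of $M\setminus Z$ *cells*. A cell $\mathcal C$ can be reached from a cell meeting $\omega$ by crossing walls. Let $\Pi(\mathcal C)\ge1$ be the smallest possible product of the ratios $k_i^+/k_i^-$ over the walls crossed, and set
$$\kappa=\max_i\Bigl(k_i^+\min\{\Pi(\mathcal C):\mathcal C\text{ adjacent to }Z_i\}\Bigr). \tag{1.2}$$

**Theorem 1.5.** *Under Assumption A2, each eigenfunction with eigenvalue $\lambda$ satisfies $\|\varphi\|\le Ce^{C\lambda^{\kappa/2}}\|\varphi\|_\omega$, and*
$$\|u\|\le Ce^{C\lambda^{\kappa/2}\log(2+\lambda)}\|u\|_\omega,\qquad u\in\mathcal E(\lambda).$$
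*Hence $(E_s)$ is null-controllable from $\omega$ in every time when $s>\kappa/2$.*

Suppose that $V=|x|^\beta a(x,y)$ near each $Z_i$, with $a$ Lipschitz and positive definite. Then $\Pi=1$ and the condition reads $s>(\beta+2)/4$. So the power found in [AS, JW] persists for $y$-dependent coefficients, every $\beta>0$ and every open set.

If only some of the $y$-directions degenerate, then $k_i^-=1$ and (1.2) is a *product* of orders, where Theorem 1.3 has their maximum. This is not a defect of the proof. Given integers $k,L\ge2$, let $M=(\mathbb R/(2L-1)\pi\mathbb Z)\times\mathbb T^2$ and
$$\mathcal L_0=-\partial_x^2-\sin^{2k-2}x\,\partial_{y_1}^2-\partial_{y_2}^2,\qquad \omega=\{|x-(L-\tfrac12)\pi|<\tfrac14\}.$$
This operator is analytic of step $k$, while $\kappa=k^L$. Let $\mathcal W$ be the Fréchet space of smooth real functions on $M$ vanishing to infinite order on $\{x=0\}$.

**Theorem 1.6.** *For $W$ in a residual subset of $\mathcal W$ and every $a<k^L/2$, the operator $\mathcal L_0+W$ has normalized eigenfunctions with eigenvalues $\lambda_j\to\infty$ and*
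$$\|\varphi_j\|_\omega\le e^{-\lambda_j^a}.$$
*For such $W$ and $\mathcal L=\mathcal L_0+W+\|W\|_\infty$, equation $(E_s)$ is null-controllable from $\omega$ in every time if $s>k^L/2$, and in no time if $s<k^L/2$.*

**Remark 1.7.** Conjugation by its positive ground state turns $\mathcal L_0+W$, up to an additive constant, into the sub-Laplacian of the same analytic metric with respect to a smooth density. Thus Theorem 1.3 fails in dimension three for smooth densities arbitrarily close to Lebesgue measure, although unique continuation holds in these examples.

**Remark 1.8.** We do not know whether the $\varepsilon$ in Theorem 1.4 or the logarithm in Theorem 1.5 can be removed. We treat neither the critical power itself nor the non-compact setting of [AS, JW].

### 1.3. Method of proof and organization of the paper

A sum of eigenfunctions will be viewed as one component of a vector-valued eigenfunction.

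**Definition 1.9.** Let $\Lambda\ge1$. A *$\Lambda$-system* is a function $U\in L^2(M;\ell^2)$, with components in the domain of $\mathcal L$, such that $\mathcal LU=GU$ for a constant operator $G$ on $\ell^2$ with $\|G\|\le\Lambda$ and $\|[G^*,G]\|\le\Lambda^{3/2}$.

Since $\Lambda$ can be increased, we always assume that it is large.

In both positive results we first cross the degenerate set at the scale of one wavelength, with uncontrolled constants. Carleman estimates on the two sides then upgrade this to an exponential bound. On surfaces (Section 2), isothermal coordinates make the degenerate set look, at each small scale, like a bounded number of parallel lines, and we argue by induction on scales. Under Assumption A2 (Section 3), the first crossing comes from a frequency function of Almgren type, a tool used for Grushin operators by Garofalo [Ga].

Section 4 constructs the eigenfunctions of Theorem 1.6 by gluing modes with different decay rates, in the tradition of the examples of Cohen and Pliś [Hö, §13.6]. Section 5 deduces the theorems.

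We use two classical facts from [ARRV]. Let $F$ solve a divergence-form elliptic equation, with Lipschitz principal coefficients and bounded potential, in a connected open set $\Omega$. Then, for some $\vartheta\in(0,1)$:

- **(E1)** if $O\subset\Omega$ is open and nonempty and $K\subset\Omega$ is compact, then $\|F\|_K\le C\|F\|_O^\vartheta\|F\|_\Omega^{1-\vartheta}$;
- **(E2)** if $\Omega=(0,2)\times\omega_0$, $(\partial_t^2-\mathcal L)F=0$, $F|_{t=0}=0$, $\partial_tF|_{t=0}=g$ and $\omega'\Subset\omega_0$, then $\|F\|_{(0,1)\times\omega'}\le C\|g\|_{\omega_0}^\vartheta(\|F\|_\Omega+\|g\|_{\omega_0})^{1-\vartheta}$.

## 2. Propagation of smallness on surfaces

**Proposition 2.1.** *Under Assumption A1, for every $\omega$ and $\varepsilon>0$, all $\Lambda$-systems satisfy $\|U\|\le\exp(C\Lambda^{k/2+\varepsilon})\|U\|_\omega$.*

The proof only uses the inequality $|\mathcal LU|\le\Lambda|U|$.

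### 2.1. Isothermal coordinates

Fix a point of $M$. Some $X_i$ is nonzero there, so the equation $\sum(X_ix)^2=1$ has a smooth local solution $x$. Complete it by a first integral $y$ of $\sum(X_ix)X_i$ to get coordinates centred at the point. The principal symbol becomes $\xi^2+V\eta^2$ with $V=\sum(X_iy)^2$. Multiplying $U$ by the square root of the density gives a function $u$ with
$$|Pu|\le C\Lambda|u|,\qquad P=\partial_x^2+\partial_yV\partial_y. \tag{2.1}$$

The function $V(\cdot,0)$ vanishes at $0$ to some order $m\le2k-2$. Otherwise $X_iy=O(|x|^k+|y|)$. Giving $x,y$ the weights $1,k+1$, each $X_i$ would then lower weights by at most one, and all brackets of length at most $k$ would annihilate $y$ at the origin.

By the Malgrange preparation theorem,
$$V=e(x,y)\prod_{j=1}^m(x-x_j(y)),$$
with $e$ smooth and nonvanishing and $x_j(y)\in\mathbb C$. We work in a rectangle $|x|<x_*$, $|y|<y_*$. Here $x_*$ is so small that all our constructions are valid in a rectangle three times larger, and $y_*$ is so small that $|x_j(y)|<x_*/4$.

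Since $V\ge0$, we have $|\nabla V|^2\le CV$. So $f=\sqrt V$ is Lipschitz and $|f_{yy}|\le C/f$. For every $y$, every interval $I$ and $t\le1$, the factorization gives
$$\int_If\,dx\ge c|I|^k,\qquad |\{x:f<t\}|\le Ct^{1/k}. \tag{2.2}$$

Put $r(x,y)=\int_0^xf(x',y)\,dx'$. Its derivative $r_y=\int_0^xf_y$ is Lipschitz in $x$. Splitting this integral according to whether $f$ is smaller or larger than $|y-y'|^{1/2}$, we get
$$|r_y(x,y)-r_y(x,y')|\le C|y-y'|^{1/(2k)}.$$
By (2.2), $(x,y)\mapsto(r,y)$ is a homeomorphism with Hölder inverse, so $r_y$ is a Hölder function of $(r,y)$. In the new coordinates,
$$(|g_x|^2+V|g_y|^2)\,dx\,dy=f\,\bigl(|\partial_rg|^2+|\partial_yg+r_y\partial_rg|^2\bigr)\,dr\,dy .$$
The form in parentheses has Hölder coefficients and determinant one. By the Korn–Lichtenstein theorem [Ch], a local $C^{1,\alpha}$ diffeomorphism $(r,y)\mapsto z=(z_1,z_2)$ turns the right side into $f|\nabla g|^2dz$.

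In the rest of this section, $\nabla$, $\Delta$ and discs refer to $z$. We have $dx\,dy=Jf^{-1}dz$ with $J\asymp1$. Where $f>0$, the map $z$ is smooth and
$$\Delta g=-\nabla\log f\cdot\nabla g+Jf^{-2}Pg. \tag{2.3}$$
Set $v=f^{-1/2}u$. On each subset of the chart, its $L^2(dz)$ norm is comparable with the norm of $U$. Let $\tau$ be a large parameter with
$$\Lambda\le\tau^{2/k}/\log\tau . \tag{2.4}$$
Finally let $S(y_0)=\{0,\operatorname{Re}x_1(y_0),\dots,\operatorname{Re}x_m(y_0)\}$ and
$$\rho_{y_0}(x)=\min_{x'\in S(y_0)}|r(x,y_0)-r(x',y_0)|.$$

**Lemma 2.2.** *Consider the inequality*
$$|\Delta v|\le C\rho^{-1}(|\nabla v|+\tau|v|). \tag{2.5}$$

*(i) It holds at $(x,y)$ with $\rho=\rho_{y_0}(x)$, provided $\tau\rho\gtrsim1$ and $|y-y_0|\le c\rho^{1-1/k}$.*

*(ii) There is $\alpha>0$ with the following property. For each point $\zeta$ there is a union $\Sigma$ of at most $2k$ parallel lines such that, for small $t$, (2.5) holds with $\rho=\operatorname{dist}(z,\Sigma)$ at all $z\in B(\zeta,t)$ where $\rho\ge\max(t^{1+\alpha},1/\tau)$.*

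*Proof.* (i) Let $\delta=\operatorname{dist}(x,S(y_0))$ and $f_0=f(x,y_0)$. The factorization shows that $f_0\ge c\delta^{k-1}$, that $f(x',y_0)\le Cf_0$ for $|x'-x|\le\delta$, and that $f(x',y_0)\asymp f_0$ for $|x'-x|\le\delta/2$. Hence $\rho\le Cf_0\delta$ and $f_0\ge c\rho^{1-1/k}$.

As $f$ is Lipschitz, the condition on $y$ gives $f(x',y)\asymp f_0$ for $|x'-x|\le\delta/2$. By Markov's inequality for the polynomial $V/e$, the function $g=\log f$ satisfies $g_x^2+|g_{xx}|\le C\delta^{-2}$ at $(x,y)$. Moreover $fg_y$ and $\partial_y(Vg_y)=V_{yy}/2$ are bounded. With (2.3),
$$|\nabla g|^2+|\Delta g|\le C(f_0\delta)^{-2}\le C\rho^{-2}.$$
Applying (2.3) to $u$ now yields $|\Delta v|\le C\rho^{-1}|\nabla v|+C(\rho^{-2}+\Lambda f_0^{-2})|v|$. Finally $\Lambda f_0^{-2}\le C\rho^{-2}(\tau\rho)^{2/k}\le C\tau/\rho$.

(ii) Let $\zeta=z(x_0,y_0)$. On $B(\zeta,t)$, for some $\alpha'>0$,
$$r(x,y_0)=r(x,y)-r_y(x_0,y_0)(y-y_0)+O(t^{1+\alpha'})=l(z)+O(t^{1+\alpha'}),$$
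where $l$ is affine and $|\nabla l|\asymp1$. Take $\Sigma=l^{-1}(r(S(y_0),y_0))$ and $\alpha<\min(\alpha',1/k)$. If $\operatorname{dist}(z,\Sigma)\ge t^{1+\alpha}$, this distance is comparable with $\rho_{y_0}(x)$, and (i) applies. ∎

### 2.2. Two estimates in the elliptic region

Define $w(z)=\log\|v\|_{B(z,1/\tau)}\in[-\infty,\infty)$.

**Lemma 2.3.** *Assume that (2.5) holds on $B(\zeta,2\rho)$ for a number $\rho\ge1/\tau$.*

*(i) For some $\vartheta\in(0,1)$, $\ \|v\|_{B(\zeta,\rho/2)}\le e^{C\tau\rho}\|v\|_{B(\zeta,\rho/4)}^\vartheta\|v\|_{B(\zeta,\rho)}^{1-\vartheta}$.*

*(ii) There is $R\ge400$, depending only on the constant in (2.5), such that the following holds. If $\tau\rho\ge R$, $w(\zeta)>-\infty$, $p\ge\max(\tau,|q|)$ and $\theta=\tau^{-1/2}\rho^{-3/2}$, then the inequality*
$$w(\zeta+z)\le w(\zeta)+pz_1+qz_2+p\theta(z_2^2-4z_1^2)$$
*fails for some $|z|\le\rho$.*

*Proof.* Rescale so that $\zeta=0$ and $\rho=1$. For compactly supported $g$ and a real weight $\Psi$ with $\Delta\Psi=\nu>0$ constant,
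$$\nu\int e^{2\Psi}\bigl(|\nabla g|^2+|\nabla\Psi|^2|g|^2\bigr)\le C\int e^{2\Psi}|\Delta g|^2. \tag{2.6}$$
To see this, apply Hörmander's inequality $\int e^{2\Psi}\Delta\Psi|F|^2\le2\int e^{2\Psi}|\bar\partial F|^2$ to $F=\partial g$ and $F=\partial\bar g$. Then use $\int e^{2\Psi}|\nabla g|^2\ge\int e^{2\Psi}(|\nabla\Psi|^2+\Delta\Psi)|g|^2$.

If $\nu$ is large and $|\nabla\Psi|\ge\tau/2$, the left side of (2.6) absorbs the right side of (2.5). Gradients in cutoff terms are estimated by Caccioppoli's inequality.

(i) Take $\Psi=K|z|^2-N\log|z|$, with $K$ large and fixed and $N\ge\tau+2K$. Use a cutoff equal to $1$ for $1/8\le|z|\le3/4$. This gives
$$\|v\|_{B(0,1/2)}\le C\tau\bigl(e^{CN}\|v\|_{B(0,1/4)}+(2/3)^N\|v\|_{B(0,1)}\bigr),$$
and we optimize in $N$.

(ii) Suppose that the inequality holds for all $|z|\le1$. Take $\Psi=-pz_1-qz_2+p\theta(3z_1^2-2z_2^2)$. Then
$$\Delta\Psi=2p\theta\ge2\sqrt R,\qquad|\nabla\Psi|\ge p/2,\qquad w+\Psi\le w(0)-p\theta|z|^2 .$$
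Use a cutoff equal to $1$ on $B(0,1/2)$ and supported in $B(0,3/4)$. Cover the annulus between them by $O(\tau^2)$ discs of radius $1/(2\tau)$. Since $\Psi$ varies by $O(p/\tau)$ on discs of radius $1/\tau$, we obtain
$$1\le C\tau^2\exp(Cp/\tau-p\theta/4).$$
As $p\theta=(p/\tau)\sqrt\tau$ and $p\ge\tau$, this is false for $\tau\ge R$ if $R$ is large. ∎

### 2.3. Induction on scales

Let $\sigma\in(0,1]$ and $\ell=\tau^{-\sigma}$. Call a point $\zeta$ *$(A,\sigma)$-tame* if $w(\zeta)>-\infty$ and
$$w(z)\le w(\zeta)+A\tau|z-\zeta|\qquad\text{for }|z-\zeta|\le\ell\log\tau .$$

**Proposition 2.4.** *Given $\sigma\in(0,1]$, $A\ge1$ and a compact subset of the chart, there is $A'$ such that the following holds for large $\tau$. If $\zeta$ is an $(A,\sigma)$-tame point of this subset, then every disc of radius $\ell/A$ centred in $B(\zeta,A\ell)$ contains a point where $w\ge w(\zeta)-A'\tau\ell$.*

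*Proof.* **Step 1: the case $\sigma=1$.** If the statement fails, there are $\tau_n\to\infty$, functions $u_n$, tame points $\zeta_n=z(x_n,y_n)$, and points $\zeta_n'\in B(\zeta_n,A/\tau_n)$ with $w(\zeta_n')-w(\zeta_n)\to-\infty$.

Define $\delta_n$ by $\delta_n\max_{|x-x_n|\le\delta_n}f(x,y_n)=1/\tau_n$. By (2.2), $\delta_n\le C\tau_n^{-1/k}$. In the variables $x=x_n+\delta_n\xi$, $y=y_n+\eta/\tau_n$,
$$P_n:=\delta_n^2P=\partial_\xi^2+\partial_\eta f_n^2\partial_\eta,\qquad f_n=\delta_n\tau_nf,\qquad|\partial_\eta f_n|\le C\delta_n .$$
Along a subsequence, $f_n^2$ converges locally uniformly to a nonzero polynomial $V_0(\xi)\ge0$. The maps $\tau_n(z-\zeta_n)$ converge to an invertible linear function of $(\int_0^\xi\sqrt{V_0},\eta)$, which is a homeomorphism of the plane.

Let $D_n,D_n',\Omega_n$ be the preimages of $B(\zeta_n,1/\tau_n)$, $B(\zeta_n',1/\tau_n)$ and $B(\zeta_n,(A+3)/\tau_n)$. By tameness, (2.1) and (2.4), there are $\epsilon_n\to0$ with
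$$\|u_n\|_{\Omega_n}^2+\epsilon_n^{-1}\bigl(\|u_n\|_{D_n'}^2+\|P_nu_n\|_{\Omega_n}^2\bigr)\le C\|u_n\|_{D_n}^2 .$$
Some scalar component satisfies the same inequality with nonzero right side. Call it $u_n$ again and normalize $\|u_n\|_{D_n}=1$.

By Caccioppoli's inequality, $\partial_\xi u_n$ and $f_n\partial_\eta u_n$ are locally bounded in $L^2$. This gives compactness in $L^2_{\rm loc}$ away from the finitely many lines where $V_0=0$. The bound on $\partial_\xi u_n$ prevents concentration near these lines.

We obtain a nonzero solution of $(\partial_\xi^2+V_0\partial_\eta^2)u=0$ in a connected open set, vanishing on an open subset. The operator has polynomial coefficients and is elliptic off finitely many non-characteristic lines. This contradicts Holmgren's theorem.

**Step 2: from $\sigma$ to $\sigma'\in(\sigma/(1+\alpha),\sigma)$.** Finitely many such steps reach any exponent. Put $\ell'=\tau^{-\sigma'}$, so that
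$$\ell\log\tau=o(\ell'),\qquad(\ell'\log\tau)^{1+\alpha}=o(\ell).$$
Let $\zeta$ be $(A,\sigma')$-tame. We may assume that $\zeta=0$, that $w(0)=0$, and that the lines $\Sigma$ of Lemma 2.2(ii) are vertical. Let $d(z_1)$ be the distance to them. Then (2.5) holds with $\rho=d$ in $B(0,\ell'\log\tau)\cap\{d\ge\ell\}$.

Suppose that $w<-A'\tau\ell'$ on a disc of radius $\ell'/A$ centred in $B(0,A\ell')$. For some $c=c(A)>0$, it contains a disc of radius $c\ell'$ centred on a line $z_1=t_0$ with $d(t_0)\ge10c\ell'$. By symmetry assume $t_0\le0$. Apply Lemma 2.3(i) repeatedly along this line, using tameness to bound the largest discs. For any fixed $Y$ and $A''$, taking $A'$ large enough gives
$$w\le-A''\tau\ell'\qquad\text{for }|z_1-t_0|\le c\ell',\quad|z_2|\le Y\ell'. \tag{2.7}$$

*The barrier.* On $I=[t_0-c\ell',3\ell']$ set
$$\rho(z_1)=\min\bigl\{\ell'(\tau\ell')^{-1/3},\ \max(d(z_1)/4,1/\tau)\bigr\},\qquad\theta=\tau^{-1/2}\rho^{-3/2}.$$
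Then $\theta\ge1/\ell'$ and $\int_I\theta\le C(A)$. The set $\{d\le4R\ell\}$ consists of at most $2k$ intervals, each of length at most $16kR\ell$. Let $a_i$ be their left endpoints.

We define a concave increasing function $\phi$ on $I$, with $\phi(0)=0$, by prescribing $\phi'$ from right to left. Start with $\phi'(3\ell')=2A\tau$ and require $\phi''=-40\theta\phi'$, except at the points $a_i$. On reaching $a_i$ we have $\phi'(a_i+)\le A_i\tau$ for a constant $A_i\ge2A$ depending only on $A$ and on the number of earlier jumps. Let $A_i'$ be the constant that the proposition provides for the exponent $\sigma$ and the parameter $2A_i+16kR+3$. Set
$$\phi'(a_i-)=(A_i'+3A_i)\tau .$$
There are at most $2k$ jumps, so $\phi'\le C(A)\tau$. Put
$$\Phi(z)=\phi(z_1)+2A\tau\Bigl(\sqrt{\ell'^2+z_2^2}-\ell'\Bigr),\qquad\mathcal Q=I\times[-Y\ell',Y\ell'].$$

By tameness, $w<\Phi$ where $z_1>2\ell'$. If $Y$ is large, the same is true where $|z_2|\ge Y\ell'/2$. If $A''$ is then large, (2.7) gives $w<\Phi$ where $|z_1-t_0|\le c\ell'$. Since $w(0)=\Phi(0)$, the maximum of $w-\Phi$ on $\mathcal Q$ is attained at a point $\zeta^*$ at distance at least $c\ell'$ from $\partial\mathcal Q$. Thus
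$$w(z)-w(\zeta^*)\le\Phi(z)-\Phi(\zeta^*)\qquad\text{on }\mathcal Q. \tag{2.8}$$

*First case: $d(\zeta_1^*)>4R\ell$.* Let $\rho,\theta$ and $p=\phi'$ be evaluated at $\zeta_1^*$. Then $\tau\rho\ge R$. Within distance $\rho$ of $\zeta_1^*$, the function $\log\phi'$ decreases at rate at least $20\theta$. Since $20\theta\rho\le1$, it follows that
$$\phi(\zeta_1^*+t)\le\phi(\zeta_1^*)+pt-4p\theta t^2\qquad(|t|\le\rho).$$
Also $|\partial_2\Phi|\le2A\tau\le p$ and $\partial_2^2\Phi\le2A\tau/\ell'\le p\theta$. So (2.8) contradicts Lemma 2.3(ii).

*Second case: $\zeta_1^*$ lies in the interval starting at $a_i$.* By concavity of $\phi$ and (2.8), the point $\zeta^*$ is $(2A_i,\sigma)$-tame. So the disc of radius $\ell$ centred at $(a_i-2\ell,\zeta_2^*)$ contains a point $z$ with $w(z)-w(\zeta^*)\ge-A_i'\tau\ell$. But at this point
$$\Phi(z)-\Phi(\zeta^*)\le-\ell\phi'(a_i-)+2A\tau\ell<-A_i'\tau\ell,$$
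which contradicts (2.8). ∎

### 2.4. Proof of Proposition 2.1

Cover $M$ by finitely many half-size rectangles $|x|<x_*/2$, $|y|<y_*/2$. Normalize $U$ so that $\|U\|\asymp1$ and the norm of $v$ is at most $1$ in each chart. Fix a large $b_0$ and put $\ell=\Lambda^{-k/(2b_0)}$. For $b\ge b_0$, call $\zeta$ *$b$-visible* if
$$\|v\|_{B(\zeta,\ell)}\ge\exp(-\ell^{-b}).$$
Given such a point, we take $\tau=\ell^{-b-1}$, which satisfies (2.4), and we can make two kinds of moves.

*(a) Short jumps.* Let $|\zeta'-\zeta|\le A\ell$ with $A$ fixed. Some $\zeta''\in B(\zeta,\ell)$ has $w(\zeta'')\ge-2\tau\ell$. Consider a maximum point of $w(z)-\tau|z-\zeta''|$. Since $w\le0$, it lies within $2\ell$ of $\zeta''$ and has $w\ge-2\tau\ell$. It is $(1,\frac1{b+1})$-tame. By Proposition 2.4, $\zeta'$ is $(b+1)$-visible.

*(b) Elliptic moves.* Let $\zeta,\zeta'$ be joined by a segment of a line $y=y_0$ on which $\rho_{y_0}\ge C\ell$. By Lemma 2.2(i), (2.5) holds on the discs of radius $c\rho_{y_0}$ centred on the segment. We therefore pass from $B(\zeta,\ell)$ to $B(\zeta',\ell)$ by $O(\log(1/\ell))$ applications of Lemma 2.3(i). Each one replaces a lower bound $e^{-N}$ by $e^{-C(N+\tau)}$. Hence $\zeta'$ is $(b+C_1)$-visible, with $C_1$ *independent of $b$*. The same applies along the line $x=x_*/3$, where $\rho_y(x)\gtrsim1$.

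Since $S(y_0)$ has at most $2k$ points, any two points of a half-size rectangle are joined by a bounded number of moves. By the pigeonhole principle, some chart contains a $b_0$-visible point. In the same way, a $b$-visible point in the overlap of two charts yields a $(b+1)$-visible point in the second chart.

We thus reach a fixed point of $\omega$ with $b\le b_0+C_2$, where $C_2$ is independent of $b_0$. Therefore
$$\|U\|_\omega\ge c\exp\bigl(-\Lambda^{\frac k2(1+C_2/b_0)}\bigr),$$
and it remains to take $b_0$ large. ∎

## 3. Propagation of smallness near a degenerate submanifold

**Proposition 3.1.** *Under Assumption A2, all $\Lambda$-systems satisfy $\|U\|\le\exp(C\Lambda^{\kappa/2})\|U\|_\omega$.*

We first work near one $Z_i$ and drop the index from $n,\beta^\pm,k^\pm$. Shrink $r_0$ so that $C_0r_0\le1$, and let $\mu\ge\sqrt\Lambda$.

If $n=1$, put $\xi=\mu x$ and regard functions as maps from $\xi$ into $\mathcal H=L^2(Z_i;\ell^2)$, whose norm we write $|\cdot|$. Then $\mu^{-2}\mathcal L=-\partial_\xi^2+B(\xi)+\mu^{-2}W$, where $B(\xi)$ has the quadratic form
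$$b_\xi(g)=\mu^{-2}\int V(\xi/\mu,y)\nabla g\cdot\overline{\nabla g}\,dy .$$

If $n\ge2$, put $\xi=-\mu|x|$, take $\mathcal H=L^2(\mathbb S^{n-1}\times Z_i;\ell^2)$, and multiply functions by $|\xi|^{(n-1)/2}$. This adds $-\xi^{-2}\Delta_{\mathbb S^{n-1}}$ to $B$ and a constant multiple of $\xi^{-2}$ to the potential.

In both cases $b'=\partial_\xi b_\xi$ satisfies
$$b'\ge2ab,\qquad a=\frac\gamma\xi-\frac{C_0}\mu,\qquad\gamma=\begin{cases}\beta^+/2,&\xi<0,\\ \beta^-/2,&\xi>0.\end{cases} \tag{3.1}$$
For $n=1$ we also have
$$-b\le\xi b'\le Cb,\qquad b_{\xi'}\le Cb_\xi\quad\text{when }|\xi'|\le2|\xi|. \tag{3.2}$$
Away from $\xi=0$, solutions are locally in $H^2$, which justifies the computations below.

### 3.1. Crossing a wall at unit scale

**Lemma 3.2.** *Let $n=1$. For each $\eta\in(0,1)$ there are $\delta\in(0,1)$ and $C_\eta$, independent of $\mu$, such that every finite-energy solution of $u''-Bu=F$ on $(-4,4)$ satisfies*
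$$\|u\|_{(-1,1)}\le\eta\|u\|_{(-4,4)}+C_\eta\bigl(\|u\|_{(-4,-\delta)}+\|F\|_{(-4,4)}\bigr).$$

*Proof.* The Dirichlet problem on $(-4,4)$ with source $F$ has a solution of norm at most $C\|F\|$. Subtracting it, we may assume $F=0$. It then suffices to exclude
$$\|u\|_{(-4,4)}=1,\qquad\|u\|_{(-1,1)}\ge\eta,\qquad\|u\|_{(-4,-\delta)}\le\epsilon$$
for suitable $\delta$ and $\epsilon$. Set
$$H(r)=|u(r)|^2+|u(-r)|^2,\qquad J(r)=\int_{-r}^rb(u),\qquad D(r)=J(r)+\int_{-r}^r|u'|^2 .$$
Then $H'=2D$ and $D^2\le H\sum_\pm|u'(\pm r)|^2$.

The function $e=|u'|^2-b(u)$ is integrable, and $e'=-b'(u)$ for $\xi\ne0$. By (3.2),
$$r\bigl(e(r)+e(-r)\bigr)=\int_{-r}^r(e+\xi e')\le D-J .$$
Hence $D'\ge2D^2/H-(D-J)/r$, and $N=rD/H$ satisfies
$$N'\ge J/H. \tag{3.3}$$
As $H$ is nondecreasing, $H(1)\ge\eta^2$ and $H(3)\le1$. From $(\log H)'=2N/r$ we get $N(2)\le N_0:=3\log(1/\eta)$. Consequently, for $r\le1$,
$$H(2r)\le4^{N_0}H(r),\qquad H(r)\ge\eta^2r^{2N_0}.$$

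Let $\delta\le r\le1$ and $t\in(r,2r)$. Test the equation against $(t-\xi)_+\chi(\xi/r)\,u(t)$, where $\chi$ is smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Using (3.2), we find
$$|u(t)|^2\le Cr^{-1/2}\epsilon|u(t)|+Cr^{3/2}J(2r)^{1/2}b_t(u(t))^{1/2}.$$
Integration in $t$ gives
$$rH(r)\le\int_r^{2r}H\le C\epsilon^2+Cr^2J(2r).$$
If $\epsilon$ is small in terms of $\eta$ and $\delta$, it follows that $J(2r)/H(2r)\ge c4^{-N_0}/r$. Now (3.3) yields $N_0\ge c4^{-N_0}\log(1/\delta)$, which is false for small $\delta$. ∎

### 3.2. Carleman estimates on each side

On either side of $\xi=0$, let $\nu=\min(1,2\gamma)$ if $\gamma>0$ and $\nu=1$ otherwise. For $K\ge1$ and $0<|\xi|\le\mu r_0$, set
$$\theta=\frac1\mu+(1+|\xi|)^{-1-\nu},\qquad p=K|\xi|^\gamma\exp\Bigl(-\frac{C_0\xi}\mu-\int_0^\xi\theta\Bigr),\qquad\phi(\xi)=\int_0^\xi p .$$
Then $p\asymp K|\xi|^\gamma$ and $p'=(a-\theta)p$.

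**Lemma 3.3.** *Let $\delta>0$ and $K\ge K(\delta)$. If $u\in H^2$ is supported in $\{\delta\le\xi<\mu r_0\}$ or in $\{\delta\le-\xi<\mu r_0\}$, then*
$$\int\theta e^{-2\phi}|u|^2\le\int e^{-2\phi}|\mu^{-2}(\mathcal L-G)u|^2 .$$

*Proof.* Write $\mu^{-2}G=G_1+iG_2$ with $G_j$ self-adjoint. Then $\|G_j\|\le1$ and $\|[G_1,G_2]\|\le1/\mu$. With $v=e^{-\phi}u$,
$$e^{-\phi}(\partial_\xi^2-B+\mu^{-2}G)u=Sv+Av-mv,$$
where $m=2ap$ and
$$S=\partial_\xi^2+p^2-B+G_1,\qquad A=2p\partial_\xi+p'+m+iG_2 .$$
Integration by parts gives
$$\begin{aligned}2\operatorname{Re}\langle Sv,Av\rangle=\int\Bigl[&(4\theta-8a)p|v'|^2+2p(b'-2ab)(v)+(4\theta p^3+p'''+m'')|v|^2\\&+\langle(2mG_1+i[G_1,G_2])v,v\rangle\Bigr].\end{aligned}$$
The term in $b$ is nonnegative by (3.1). For large $K$ we have $p\ge1$ and $|a|\le p/4$. Expressing $2pv'$ through $Av$, we get
$$8|a|p|v'|^2\le|Av|^2+C(p'^2+m^2+|m|)|v|^2 .$$
Now $\|Sv+Av\|^2\ge2\operatorname{Re}\langle Sv,Av\rangle+\|Av\|^2$. Therefore
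$$2\|Sv+Av-mv\|^2\ge\int(4\theta p^3-C\mathcal R)|v|^2,$$
where
$$\mathcal R=|p'''|+|m''|+p'^2+m^2+|m|+\frac1\mu\le C_\delta\Bigl(\frac{p^2}{\xi^2}+\frac{\gamma p}{|\xi|}+\frac p\mu\Bigr)\le\frac{C_\delta}K\theta p^3 .$$
The squares of the remaining potentials are at most $C_\delta\theta$. They too are absorbed for large $K$. ∎

**Proposition 3.4.** *Let $\mathcal O$ be a connected component of $\{r_0/4<|x|<r_0\}$. For every $\Lambda$-system and every $\mu\ge C\sqrt\Lambda$,*
$$\|U\|_{\{|x|<r_0/4\}}\le e^{C\mu^{k^+}}\|U\|_{\mathcal O}+e^{-c\mu^{k^-}}\|U\| .$$

*Proof.* All norms are taken in the rescaled variables. Gradients in cutoff terms are controlled by the Caccioppoli inequality
$$\|\nabla(\chi U)\|^2\le\||\nabla\chi|U\|^2+\Lambda\mu^{-2}\|\chi U\|^2, \tag{3.4}$$
where $\chi$ depends only on $\mu x$ and $\nabla$ is the gradient in this variable.

Let $n=1$. We may assume $\mathcal O\subset\{x<0\}$. Put $X=\|U\|_{(-4,4)}$.

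*The far side.* Apply Lemma 3.3 with $K=K(1/4)$ and a cutoff equal to $1$ on $[1/2,\mu r_0/2]$ and supported in $[1/4,3\mu r_0/4]$. This gives
$$\|\theta^{1/2}e^{-\phi}U\|_{(1,\mu r_0/2)}\le C\bigl(\|U\|_{(0,1)}+e^{-\phi(\mu r_0/2)}\|U\|\bigr). \tag{3.5}$$
In particular
$$X\le C_1\bigl(\|U\|_{(-4,1)}+e^{-\phi(\mu r_0/2)}\|U\|\bigr)$$
with $C_1\geq1$. Take $\eta=1/(4C_1)$, and let $\delta,C_\eta$ be given by Lemma 3.2.

*The observed side.* Here we use a new, larger $K$, and a cutoff equal to $1$ on $[-\mu r_0/2,-\delta/2]$ and supported in $[-3\mu r_0/4,-\delta/4]$. For $\xi\le-\delta$ we have $|\phi(\xi)|-|\phi(-\delta/2)|\ge c_\delta K(1+|\xi|)$. Therefore
$$\|U\|_{(-\mu r_0/2,-\delta)}\le C_\delta e^{-c_\delta K}X+e^{CK\mu^{k^+}}\|U\|_{\mathcal O}. \tag{3.6}$$

*Combining the two.* Apply Lemma 3.2 with $F=\mu^{-2}(W-G)U$. If $K$ and $\mu^2/\Lambda$ are large enough, it gives together with (3.6)
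$$\|U\|_{(-\mu r_0/2,1)}\le2\eta X+e^{C\mu^{k^+}}\|U\|_{\mathcal O}.$$
By the choice of $\eta$, the term in $X$ can be absorbed, so
$$\|U\|_{(-\mu r_0/2,1)}\le e^{C\mu^{k^+}}\|U\|_{\mathcal O}+Ce^{-\phi(\mu r_0/2)}\|U\| .$$
Insert this in (3.5). The result follows because $\theta\ge1/\mu$, $\phi(\mu r_0/4)\le C\mu^{k^-}$ and $\phi(\mu r_0/2)-\phi(\mu r_0/4)\ge c\mu^{k^-}$.

For $n\ge2$, (3.6) holds with $\delta=1$ and $X=\|U\|_{\{\mu|x|<4\}}$. Poincaré's inequality and (3.4) give $X\le C\|U\|_{\{1<\mu|x|<4\}}$. Taking $K$ large concludes the proof. ∎

### 3.3. Proof of Proposition 3.1

Let $\|U\|=1$. The function $F(t)=\sum_jt^{2j}G^jU/(2j)!$ solves $(\partial_t^2-\mathcal L)F=0$. Pointwise, $|F(t)|\le e^{|t|\sqrt\Lambda}|U|$, and $|F(t)|\ge|U|/4$ when $|t|\le\Lambda^{-1/2}$. Apply (E1) to each component and sum with Hölder's inequality. For a nonempty open subset $O$ and a compact subset $K$ of one cell, we obtain
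$$\|U\|_K\le e^{C\sqrt\Lambda}\|U\|_O^\vartheta. \tag{3.7}$$

Suppose that $\|U\|_\omega\le e^{-N}$ with $N=(R\sqrt\Lambda)^\kappa$ and $R$ large. We claim that
$$\|U\|_K\le\exp\bigl(-cN^{1/\Pi(\mathcal C)}\bigr) \tag{3.8}$$
on any fixed compact subset $K$ of a cell $\mathcal C$. For cells meeting $\omega$, this follows from (3.7). For the others we argue by induction along a chain of walls realizing $\Pi$.

Let such a chain pass from $\mathcal C$ to $\mathcal C'$ across $Z_i$. Then $\Pi(\mathcal C')=\Pi(\mathcal C)k_i^+/k_i^-\ge\Pi(\mathcal C)$, so (1.2) gives
$$\Pi(\mathcal C')\le k_i^+\Pi(\mathcal C)\le\kappa .$$
We may therefore apply Proposition 3.4 with $\mu=c'N^{1/(k_i^+\Pi(\mathcal C))}\ge c'R\sqrt\Lambda$, for a small $c'$. It gives the bound $\exp(-cN^{1/\Pi(\mathcal C')})$ near $Z_i$. Since $N^{1/\Pi(\mathcal C')}\ge R\sqrt\Lambda$, (3.7) then yields (3.8) for $\mathcal C'$.

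In the same way, apply Proposition 3.4 to every $Z_i$ from an adjacent cell with smallest $\Pi$. Altogether $1=\|U\|\le Ce^{-cR\sqrt\Lambda}$, which is false for large $R$. ∎

## 4. Eigenfunctions with anomalous decay

We use the notation of Theorem 1.6 and put $\omega_1=\{|x-(L-\frac12)\pi|<\frac12\}$.

**Proposition 4.1.** *Let $W_0\in\mathcal W$ be a trigonometric polynomial in $y$ that vanishes near $\{x=0\}$, and let $a<k^L/2$. There are $W\in\mathcal W$ arbitrarily close to $W_0$ such that $\mathcal L_0+W$ has a normalized eigenfunction with arbitrarily large eigenvalue $\lambda$ and $\|\varphi\|_{\omega_1}<e^{-\lambda^a}$.*

The mechanism is as follows. A mode oscillating in $y_2$ with frequency $\sigma$ crosses a wall without slowing its decay. Just behind the wall, it can be relayed by a mode oscillating in $y_1$ with frequency almost $\sigma^k$.

### 4.1. An approximate eigenfunction

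For $\nu\in\mathbb Z^2$ let $q_\nu(x)=\nu_1^2\sin^{2k-2}x+\nu_2^2$. Let $\eta$ be a large integer. Let $\lambda$ be the lowest eigenvalue of $-\partial_x^2+q_{(\eta,0)}$ on $[-1,1]$, with the Robin conditions $\phi'=\mp\sqrt{q_{(\eta,0)}}\,\phi$ at $\pm1$. By scaling, $\lambda\asymp\eta^{2/k}$. Put $P=\mathcal L_0+W_0-\lambda$ and fix a large integer $N$. Below, the exponents $C,C_j$ in powers of $\eta$ do not depend on $N$.

*One mode.* Consider $|\nu|\le\eta^C$ and an interval $[\alpha,\beta]$ on which $q_\nu\ge c\eta^2$ and $q_\nu'=o(q_\nu^{3/2})$. For fixed $l\in\mathbb Z^2$, solve
$$r_l'=r_l^2-q_{\nu+l}+\lambda,\qquad r_l(\beta)=\sqrt{q_\nu(\beta)} .$$
We have $|q_{\nu+l}-q_\nu|\le C_l\sqrt{q_\nu}$. For each small $\epsilon$, the region $|r_l/\sqrt{q_\nu}-1|\le\epsilon$ is invariant under the backward flow when $\eta$ is large. So $r_l=(1+o(1))\sqrt{q_\nu}$. The linear equation satisfied by $r_l-r_0$ then gives $|r_l-r_0|\le C_l$. Thus the functions $\phi_l=\exp(-\int_\alpha^xr_l)$ are comparable with $\phi_0$, which we call the *profile* of the mode.

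The formula
$$\psi(x)=\phi_l(x)\int_\alpha^x\phi_l(t)^{-2}\int_t^\beta\phi_lg\;dt \tag{4.1}$$
solves $-\psi''+(q_{\nu+l}-\lambda)\psi=g$, and $|g|\le\phi_0$ implies $|\psi|\le C\phi_0/\eta$. Start from $\psi^{(0)}=\phi_0e^{i\nu\cdot y}$ and solve $(\mathcal L_0-\lambda)\psi^{(j+1)}=-W_0\psi^{(j)}$ by applying (4.1) to the finitely many Fourier coefficients. The sum $\Psi=\sum_{j\le N}\psi^{(j)}$ satisfies, for each derivative of order $j$,
$$|\Psi|=(1+o(1))\phi_0,\qquad|\partial^j\Psi|\lesssim\eta^{C_j}\phi_0,\qquad|\partial^jP\Psi|\lesssim\eta^{C_j-N}\phi_0. \tag{4.2}$$
The derivative bounds follow from (4.1) and the differential equations.

*The central mode.* Choose $\alpha<1/8$ with $W_0=0$ for $|x|\le3\alpha$. Take $\nu=(\eta,0)$ on $[\alpha,1]$. The profile is then a multiple of the positive Robin ground state. By (4.1), the corrections $\psi^{(j)}$, $j\ge1$, are $O(e^{-c\eta}\phi_0)$ on $[\alpha,2\alpha]$, and we cut them off there. Doing the same for $x<0$, we obtain (4.2) on $[-1,1]$, with the ground state as profile. Its logarithmic derivative is $O(\eta)$ by Harnack's inequality.

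*The other modes.* Fix a small $\epsilon>0$. Starting from $\eta_0=\eta$, define
$$\sigma_i=\lfloor\tfrac12\eta_i\sin^{k-1}\tfrac12\rfloor,\qquad d_i=\sigma_i^{\epsilon-1},\qquad\eta_{i+1}=\lfloor\tfrac12\sigma_id_i^{1-k}\rfloor .$$
For $x>0$ we use the following modes:

- $\nu=(0,\sigma_i)$ on $[i\pi+\frac12,(i+1)\pi+d_i]$, for $0\le i\le L-2$;
- $\nu=(\eta_i,0)$ on $[i\pi+d_{i-1}/2,i\pi+1]$, for $1\le i\le L-1$;
- $\nu=(0,\sigma_{L-1})$ on $[(L-1)\pi+\frac12,L\pi-1]$.

They meet our requirements because $d_i\sigma_i\to\infty$. For $x<0$ we use the reflected intervals and profiles.

Normalize consecutive profiles so that they agree at the midpoint of their overlap. On the overlap, the outer profile decays at a rate at most $\frac12+o(1)$ times that of the inner one. The difference of the rates, multiplied by the length of the overlap, is at least $c\eta^\epsilon$. So each profile is $O(e^{-c\eta^\epsilon})$ times the other on the quarter of the overlap where its interval ends. The last profile and its reflection overlap around $(L-\frac12)\pi$ and have the same property.

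Cut off each mode in these quarters. Let $\Psi_1,\dots,\Psi_{4L-1}$ be the resulting functions. Let $E(x)>0$ be the sum of the profiles, cut off in the same way, and normalize so that $\max E=1$. Then
$$|\partial^jE|+|\partial^j\Psi_i|\lesssim\eta^{C_j}E,\qquad|\partial^jP\Psi_i|\lesssim\eta^{C_j-N}E,\qquad\max_i|\Psi_i|\ge E/3. \tag{4.3}$$
Moreover $E\le Ce^{-c\eta_{L-1}}$ on $\omega_1$, and $\eta_{L-1}\asymp\eta^{(k-\epsilon(k-1))^{L-1}}$. For small $\epsilon$ there is therefore $a'>a$ such that
$$E\le e^{-\lambda^{a'}}\quad\text{on }\omega_1. \tag{4.4}$$

### 4.2. Proof of Proposition 4.1

We want a real potential, so the zeros of the approximate eigenfunction need care. Let $u_0=\operatorname{Re}\sum c_i\Psi_i$, with the $c_i$ independent and uniform in the unit disc. By (4.3), at each point the probability that $|u_0|\le2\eta^{-b}E$ is at most $C\eta^{-b}$. Hence, for some choice of the $c_i$, the set
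$$\mathcal N=\{|u_0|\le2\eta^{-b}E\}\cup\{|x|\le2\eta^{-b}\}$$
has measure at most $C\eta^{-b}$. The exponent $b$ is fixed below.

Take $\Gamma=\eta^C\ge1+\lambda+\|W_0\|_\infty+\|E'/E\|_\infty^2$. Let $0\le\chi\le1$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Set
$$Q=2\Gamma\,\chi(\eta^bu_0/E)\,\chi(\eta^bx).$$
The subelliptic estimate [RS] gives $\|g\|_{L^p}^2\le C\langle(\mathcal L_0+1)g,g\rangle$ for some $p>2$. If $b$ is large, independently of $N$, Hölder's inequality yields $2\Gamma\|g\|_{\mathcal N}^2\le\frac12\langle(\mathcal L_0+1)g,g\rangle$. Since $Q=2\Gamma$ outside $\mathcal N$, we get for real $g$
$$\begin{aligned}\langle E^{-1}(P+Q)Eg,g\rangle&=\langle\mathcal L_0g,g\rangle+\int\bigl(Q+W_0-\lambda-(E'/E)^2\bigr)g^2\\&\ge\tfrac12\langle(\mathcal L_0+1)g,g\rangle .\end{aligned}$$
By the Lax–Milgram theorem there is a real $g$ with $(P+Q)(Eg)=-Pu_0$ and $\|g\|+\|\partial_xg\|\lesssim\eta^{C-N}$. It satisfies
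$$\mathcal L_0g=2\frac{E'}E\partial_xg+\Bigl(\frac{E''}E-W_0+\lambda-Q\Bigr)g-\frac{Pu_0}E .$$

We now iterate the hypoelliptic estimate [Hö, §22.2]: for some $\delta>0$ and all $t\ge0$,
$$\|g\|_{H^{t+\delta}}+\|\partial_xg\|_{H^{t+\delta}}\le C_t\bigl(\|\mathcal L_0g\|_{H^t}+\|g\|_{H^t}\bigr).$$
Each step costs a power of $\eta$ that is independent of $N$. So $\|g\|_{C^j}\lesssim\eta^{C_j-N}$.

On the support of $Q$ we have $|u_0/E|\ge\eta^{-b}\ge2|g|$ if $N$ is large. Therefore
$$W_1=\frac{Qg}{u_0/E+g}$$
is smooth and real, vanishes near $\{x=0\}$, and satisfies $\|W_1\|_{C^j}\lesssim\eta^{C_j-N}$. The function $u=u_0+Eg$ solves $(\mathcal L_0+W_0+W_1)u=\lambda u$.

We have $|u|\le CE$ everywhere and $|u|\ge\eta^{-b}E$ outside $\mathcal N$. Also $E\ge1/2$ on a set of measure at least $c\Gamma^{-1/2}$, which exceeds $2|\mathcal N|$ for large $b$. Thus $\|u\|\ge\eta^{-C}$. In view of (4.4), it remains to choose $N$ large and then $\eta$ large. ∎

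## 5. Proof of the spectral and observability inequalities

The conclusions to be proved are summarized in the following table.

| Setting | Null-controllable in every time | Sharpness |
|---|---|---|
| Assumption A1 | $s>k/2$ | attained on $\mathbb T^2$ |
| Assumption A2 | $s>\kappa/2$ | attained in the next row |
| $\mathcal L_0+W$, generic $W\in\mathcal W$ | $s>k^L/2$ | fails in every time if $s<k^L/2$ |

### 5.1. Proof of Theorems 1.4 and 1.5

An eigenfunction is itself a $\Lambda$-system with $\Lambda=\max(1,\lambda)$. So the first assertion of Theorem 1.5 is contained in Proposition 3.1.

For sums of eigenfunctions, choose a finite union $\omega'\Subset\omega$ of small balls near which $\mathcal L$ is elliptic. Under Assumption A2, take one ball in each cell meeting $\omega$, so that $\kappa$ is unchanged. By Propositions 2.1 and 3.1, every $\Lambda$-system satisfies
$$\|U\|\le e^N\|U\|_{\omega'}, \tag{5.1}$$
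with $N=C\Lambda^{k/2+\varepsilon}$ or $N=C\Lambda^{\kappa/2}$ respectively.

Let $\lambda\ge1$ and $u\in\mathcal E(\lambda)$ with $\|u\|=1$. Put $\Lambda=2\lambda$, $J=\lceil\sqrt\Lambda\rceil$ and $g_j=\min(1,j/J)^{1/2}$. Define
$$u_0=u,\qquad u_j=\frac{\mathcal Lu_{j-1}}{\Lambda g_j},\qquad(Gc)_j=\Lambda g_{j+1}c_{j+1}.$$
The commutator $[G^*,G]$ is diagonal with entries $\Lambda^2(g_j^2-g_{j+1}^2)$, so its norm is at most $\Lambda^{3/2}$. Hence $U=(u_j)$ is a $\Lambda$-system. Since $\prod_{j\ge1}g_j^{-1}\le e^{J/2}$, we have $\|u_j\|\le e^{J/2}2^{-j}$. The components with $j>CN$ are thus negligible in (5.1), and
$$1\le e^{CN}\max_{j\le CN}\|\mathcal L^ju\|_{\omega'}. \tag{5.2}$$

As in [LR, JL], consider the entire function $F(t)=\sum_jt^{2j+1}\mathcal L^ju/(2j+1)!$. It solves $(\partial_t^2-\mathcal L)F=0$ with Cauchy data $(0,u)$, and $\|F(t)\|\le|t|e^{|t|\sqrt\lambda}$ for $t\in\mathbb C$. By (E2), its primitive $F_1(t)=\int_0^tF$ satisfies
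$$\|F_1(t)\|_{\omega'}\le e^{C\sqrt\lambda}\|u\|_\omega^\vartheta\qquad(0\le t\le1).$$
The two-constants theorem in $\{|t|<3\}\setminus[0,1]$ extends this bound to the complex disc $|t|\le1$, with a smaller $\vartheta$. Cauchy's inequalities then give
$$\|\mathcal L^ju\|_{\omega'}\le(2j+2)!\,e^{C\sqrt\lambda}\|u\|_\omega^\vartheta .$$
Together with (5.2), this shows that $\|u\|_\omega\ge e^{-CN\log N}$. Both spectral inequalities follow, the logarithm being absorbed in $\varepsilon$ under Assumption A1. Theorem 1.2 gives null-controllability. ∎

### 5.2. Proof of Theorem 1.6

For $a<k^L/2$ and $R\ge1$, let $\mathcal U_{a,R}$ be the set of $W\in\mathcal W$ such that $\mathcal L_0+W$ has an eigenvalue $\lambda>R$ *all* of whose normalized eigenfunctions satisfy $\|\varphi\|_\omega<e^{-\lambda^a}$. This set is open, by continuity of spectral projectors.

To prove that it is dense, note first that the potentials $W_0$ of Proposition 4.1 are dense in $\mathcal W$. Let $W,\lambda,\varphi$ be given by that proposition, and choose a smooth $W'$ with $\mathbb 1_\omega\le W'\le\mathbb 1_{\omega_1}$. Among the eigenvalues of $\mathcal L_0+W+tW'$ issued from $\lambda$, consider the lowest one. By first-order perturbation theory, as $t\downarrow0$ its normalized eigenfunctions accumulate only at minimizers $\psi$ of $\int W'|\psi|^2$ on the unit sphere of the $\lambda$-eigenspace. These satisfy
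$$\|\psi\|_\omega\le\|\varphi\|_{\omega_1}<e^{-\lambda^a}.$$
So $W+tW'\in\mathcal U_{a,R}$ for small $t>0$.

By Baire's theorem, the intersection of the sets $\mathcal U_{a,R}$ over rational $a<k^L/2$ and integers $R$ is residual. This is the first assertion.

If $s<k^L/2$, choose $a\in(s,k^L/2)$. The corresponding eigenfunctions violate (1.1) for every $T$. If $s>k^L/2$, apply Theorem 1.5. Each wall has $k^+=k$ and $k^-=1$, and the farthest wall, $\{x=0\}$, is reached after crossing $L-1$ others. Hence $\kappa=k^L$. ∎
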